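\documentclass[notitlepage,leqno]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\newenvironment{pf}{\noindent{\sc Proof}.\enspace}{\hfill\rule{2mm}{2mm}\medskip}
\numberwithin{equation}{section}

\title{\Large\textbf{Infinitely many solutions of the Riemann mapping equation
and of the Yamabe equation in higher dimensions}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that the equation of Escobar's Riemann mapping problem has infinitely many sign-changing solutions, with unbounded energy, on every compact manifold of positive type and dimension $n\ge7$ whose boundary has no umbilic point. The same holds for the Yamabe equation on closed manifolds of positive type and dimension $n\ge11$ whose Weyl tensor has no zero. No symmetry is assumed, and both curvature conditions hold for an open and dense set of metrics.
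\end{abstract}

\section{Introduction}

As a substitute for the Riemann mapping theorem in dimension $n\ge3$, Escobar \cite{E} proposed to look for scalar-flat metrics with constant boundary mean curvature in the conformal class of a compact manifold $(M^n,g)$. We take $M$ connected and of \emph{positive type}, that is, we assume that
$$
Q(u)=\int_M\Big(|\nabla u|^2+\frac{n-2}{4(n-1)}R_gu^2\Big)+\frac{n-2}{2}\int_{\partial M}h_gu^2
$$
is coercive on $H^1(M)$. Here $R_g$ is the scalar curvature and $h_g$ the mean curvature. With $L_g=-\Delta_g+\frac{n-2}{4(n-1)}R_g$, Escobar's metrics come from the positive solutions of
\begin{equation}\tag{$P$}
L_gu=0\ \text{ in }M,\qquad \partial_\nu u+\tfrac{n-2}{2}h_gu=|u|^{\frac{2}{n-2}}u\ \text{ on }\partial M .
\end{equation}
The corresponding problem on a closed manifold is the Yamabe equation
\begin{equation}\tag{$Y$}
L_gu=|u|^{\frac4{n-2}}u\ \text{ in }M .
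\end{equation}

Positive solutions of $(P)$ are well understood. Ould Ahmedou \cite{OA} obtained them in the conformally flat case with umbilic boundary by the topological method of Bahri and Coron \cite{BC}, and Mayer and Ndiaye \cite{MN} settled the last cases of the existence problem by the same method. If $n\ge7$ and there is no umbilic point, the positive solutions form a compact set \cite{Al1}. The critical dimensions for compactness are determined in \cite{GKMW}.

Much less is known about the whole set of critical points. The functionals of $(P)$ and $(Y)$ are even, so they would have an unbounded sequence of critical values if the Palais--Smale condition held. Do infinitely many solutions survive the loss of compactness? For $(Y)$ this is known on the sphere \cite{Di,DMPP}, in the presence of continuous symmetries \cite{CF}, and for specially constructed metrics with blowing-up sequences, such as those of \cite{PV}. For general metrics the basic result is due to Ammann and Humbert.

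\begin{thm}[\cite{AH}]
If $M$ is closed, of positive type and not locally conformally flat, and $n\ge11$, then $(Y)$ has a sign-changing solution.
\end{thm}

Ho, Lee and Shin \cite{HLS} and Clapp, Pellacci and Pistoia \cite{CPP} proved analogues for boundary problems in high dimensions. These results also give one pair $\pm u$ of solutions. We prove the following.

\begin{thm}\label{t:main}
Let $(M^n,g)$ be a compact manifold of positive type.
\begin{description}
\item[(i)] If $n\ge7$ and $\partial M\neq\emptyset$ has no umbilic point, then $(P)$ has infinitely many sign-changing solutions.
\item[(ii)] If $n\ge11$, $\partial M=\emptyset$ and the Weyl tensor has no zero, then $(Y)$ has infinitely many sign-changing solutions.
\end{description}
In both cases the energies of these solutions tend to infinity.
\end{thm}

To treat both cases at once, put $X=\partial M$ in case (i) and $X=M$ in case (ii). Let $\cT$ be the trace-free second fundamental form in case (i) and the Weyl tensor in case (ii). It is a section of a bundle over $X$ of rank greater than $\dim X$. By jet transversality, it has no zero for an open and dense set of metrics. Set
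$$
m=\dim X,\quad \beta=n-2=2a,\quad \sigma=m-\beta\in\{1,2\},\quad p=1+\frac\sigma a,\quad q=p+1 .
$$
Our assumption on the dimension reads $a>2\sigma$, and we make it throughout. In particular $p<2$. Up to a constant factor, the solutions are the critical points on $H^1(M)$ of
$$
J(u)=\frac{c_*}2\,Q(u)-\frac1q\int_X|u|^q ,
$$
where $c_*>0$ is fixed in Section 2. Let $E$ be the energy of the standard bubble. Theorem \ref{t:main} follows from a more precise statement.

\begin{thm}\label{t:precise}
There is a sign-changing solution $V$ on the Euclidean ball in case (i), and on the round sphere in case (ii), with the following property. Under the hypotheses of Theorem \ref{t:main}, for every large integer $k$ the functional $J$ has a sign-changing critical point $u_k$ with
$$
J(u_k)=J(V)+kE+o(1).
$$
It consists of a conformal copy of $V$ at a scale $\la\asymp k^{-\frac{a-2\sigma}{\sigma(a+2\sigma)}}$, which carries $k$ standard bubbles at scales comparable to $\la^{\frac a{a-2\sigma}}$.
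\end{thm}

The reason for such solutions is the following. Curvature lowers the energy of a standard bubble by an amount quadratic in $\cT$. On the non-radial solution $V$ it acts linearly, and for a suitable orientation it raises the energy. A bounded number of small bubbles cannot compensate this linear term, but a large number can, and the balance is reached at a maximum of the reduced energy. We use $a>2\sigma$ and $\cT\ne0$ to hold the small bubbles at a definite scale. Lower dimensions, and tensors $\cT$ with zeros, are not treated here.

Several ingredients have predecessors. The linear term for sign-changing bubbles was studied by Premoselli and Robert \cite{PR}, as a constraint on blow-up. The competition between curvature and a background of opposite sign appears in \cite{AH,PV}. Using the number of bubbles as a parameter is an idea of Wei and Yan \cite{WY}, and maximizing over the positions of very many peaks is familiar from subcritical problems, see \cite{AWZ}. In case (ii), $V$ is a solution of the type found by del Pino, Musso, Pacard and Pistoia \cite{DMPP}, whose nondegeneracy was studied by Musso and Wei \cite{MW}. We give a short proof of existence and nondegeneracy which also covers case (i).

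In Section 2 we build approximate solutions. Section 3 contains a reduction whose constants do not depend on the number of bubbles. In Section 4 we construct $V$. We expand $J$ near infinity in Section 5 and prove Theorem \ref{t:precise} in Section 6. Three technical lemmas are proved in the Appendix.

\section{Construction of approximate solutions}

In case (i) we identify a function on $X$ with its $L_g$-harmonic extension. The form $c_*Q$ then defines a positive classical elliptic operator of order $\sigma$ on $X$. We denote its inverse, and the kernel of its inverse, by $G$. We choose $c_*$ so that $G(x,x')\sim d(x,x')^{-\beta}$ near the diagonal. Then $0<G\le Cd^{-\beta}$, where different components of $X$ are put at a fixed distance. With $N(u)=|u|^{p-1}u$, the equation is $u=GN(u)$.

\subsection*{One bubble}

Let $G_0$ be convolution with $|y|^{-\beta}$ on $\R^m$ and let $\ang y=(1+|y|^2)^{1/2}$. The standard bubble $U=c_0\ang y^{-\beta}$ solves $U=G_0U^p$. Letting $|y|\to\infty$ gives $\int U^p=c_0$. The bounded solutions of $\phi=G_0(pU^{p-1}\phi)$ are spanned by $Z_0=aU+y\cdot\nabla U$ and $Z_j=\partial_jU$, $1\le j\le m$ (see \cite{BE,DDS}).

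Fix smooth compactly supported functions $\rho=(\rho^0,\dots,\rho^m)$ with $\int\rho^jU=0$ and $\int\rho^jZ_l=\delta_{jl}$. We take $\rho^0$ radial and $(\rho^1,\dots,\rho^m)$ a radial multiple of $y$. The map
\begin{equation}\label{e:iso}
(\phi,c)\longmapsto\Big(\phi-G_0(pU^{p-1}\phi+c\cdot\rho),\ \int\rho\,\phi\Big)
\end{equation}
is an isomorphism for each norm $\sup\ang y^{j}|\phi|$, $0\le j<\beta$. Indeed, it is a compact perturbation of the identity. For an element of its kernel, pairing with $pU^{p-1}Z_l$ gives $c=0$, and then $\phi=0$.

Let $(1+\psi,\gamma_*)$ be the preimage of $(1,0)$. Then
\begin{equation}\label{e:psi}
\psi=G_0\big(pU^{p-1}(1+\psi)+\gamma_*\cdot\rho\big),\quad \int\rho\,(1+\psi)=0,\quad \gamma_*^0=-\int pU^{p-1}Z_0=ac_0,
\end{equation}
and $\psi$ and $y\cdot\nabla\psi$ tend to zero at infinity.

Around $\xi\in X$ we use the volume-preserving coordinates obtained from normal coordinates by a radial change, and we write them as $\e y$. Put
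$$
\rho_{\xi,\e}=\e^{-\sigma}\rho(y),\qquad \ang{\rho,u}=\int\rho(y)\,u\,dy=\e^{-\beta}\int_X\rho_{\xi,\e}u,\qquad B=\frac{\e^a}{(\e+d)^{\beta}},
$$
where $d=d(\cdot,\xi)$. Let $r=\beta-\frac14$, so that $a<r<\beta$. The next lemma is proved in the Appendix.

\begin{lem}\label{l:one}
For small $\e$ there are functions $b=b_{\xi,\e}$ and vectors $\gamma=\gamma_{\xi,\e}$, continuous in $(\xi,\e)$, such that:
\begin{description}
\item[(i)] $0\le b\le CB$, $\ang{\rho,b}=0$, and $b=\e^{-a}U(y)(1+O(\e+d))$ in a fixed ball about $\xi$;
\item[(ii)] $|b-G(b^p+\gamma\cdot\rho_{\xi,\e})|\le C(\e+d)^rB$;
\item[(iii)] $\e^a\gamma$, and $\e^ab$ as a function of $y\in\operatorname{supp}\rho$, are polynomials in $\e$ with coefficients continuous in $\xi$, and $\e^a\gamma=O(\e)$.
\end{description}
The upper bounds on absolute values remain valid after applying $\e\partial_\e$.
\end{lem}

With $\rho'=-\operatorname{div}(y\rho)$, define a polynomial $f(\xi,\e)$ in $\e$ by
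\begin{equation}\label{e:f}
\e\partial_\e f=-\e^\beta\,\gamma\cdot\ang{\rho',b},\qquad f(\xi,0)=0 .
\end{equation}
It will turn out to be the effect of the geometry on the energy of the bubble.

\subsection*{Backgrounds}

The model case is $X=S^m$ with $G=|x-x'|^{-\beta}$. A conformal vector field $K$ acts on functions by $\cK u=Ku+\frac am(\operatorname{div}K)u$. A bounded solution $V$ on $S^m$ is of class $C^2$. We call it \emph{nondegenerate} if every bounded solution of $\phi=G(N'(V)\phi)$ has the form $\cK V$.

We shall place positive bubbles on a background $-w$ in three situations. Each comes with a function $v$ such that $w=GN(v)$, a weight $\varpi$, and a finite family of functions $\varrho$.

\begin{description}
\item[(a)] $X$ is the given manifold, $v=w=0$, $\varpi=1$, and $\varrho$ is empty.
\item[(b)] $X=S^m$, $v=w$ is the positive constant solution, $\varpi=1$, and $\varrho$ consists of the first spherical harmonics. Here we take for $b$ the exact bubble centred at $\xi$, with its scale adjusted so that $\ang{\rho,b}=0$, and $\gamma=0$.
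\item[(c)] $V$ is a nondegenerate solution on $S^m$. For $R\in O(m+1)$ let $V_R$ be the stereographic image of $V\circ R$ on $\R^m$, and let $Z_R$ be the corresponding image of a fixed basis of the kernel. We give $M$ the metric $\la^{-2}g$, with $\la$ small. We choose $\zeta\in X$ and an orthonormal frame at $\zeta$, and let $x$ be the normal coordinates on $X$ for this metric. Then $v$ is $V_R(x)$, cut off at a distance of order $1/\la$; $\varpi=\ang{d(\cdot,\zeta)}^{-\beta}$; and $\varrho$ is $Z_R$ times a nonnegative cutoff equal to $1$ on a large fixed ball. The objects $G,b,\gamma,f$ are transported by scaling.
\end{description}

In (c) we have $|w|\le C\varpi$, $w-v\to0$ on bounded sets as $\la\to0$, and
\begin{equation}\label{e:tail}
G(\varpi^p\one_{\{d(\cdot,\zeta)>L\}})\le CL^{-\sigma}\varpi .
\end{equation}
Hence $w-GN(w)=o(\varpi)$ in all three situations.

\subsection*{Many bubbles}

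Consider $k\ge0$ distinct points $\xi_i$ and scales $\e_i$. In (c) the points lie in a fixed ball about $\zeta$. We write $b_i,B_i,\rho_i,\gamma_i,f_i,y_i$ for the objects attached to $(\xi_i,\e_i)$, and we set
$$
t_i=c_0\e_i^a,\qquad T=\sum_it_i,\qquad \pi_i=\sum_{j\ne i}t_j\,d(\xi_i,\xi_j)^{-\beta}.
$$
We always assume that the $\pi_i$ are bounded by a fixed constant. \emph{From now on $o(1)$ denotes a quantity which tends to zero as $T\to0$, and $\la\to0$ in (c), uniformly in $k$ and in the configuration.} A dot denotes any derivative $\sum s_it_i\,\partial/\partial t_i$ with constants $|s_i|\le1$.

The bound on the $\pi_i$ gives $d(\xi_i,\xi_j)\ge c\max(\e_i,\e_j)^{1/2}$. Hence the ball $D_i$ of radius $\e_i^{3/4}$ about $\xi_i$ lies in the Voronoi cell $C_i$ of $\xi_i$. Moreover
\begin{equation}\label{e:others}
\sum_{j\ne i}B_j\le C\varpi\ \text{ on }C_i,\qquad \sum_{j\ne i}b_j=\pi_i+o(1)\ \text{ on }D_i .
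\end{equation}
The first inequality follows from $d(\cdot,\xi_j)\ge d(\xi_i,\xi_j)/2$ on $C_i$. For the second, the points within distance $s$ of $\xi_i$ give an error $O(s)+o(1)$ by Lemma \ref{l:one}(i), and the others give at most $C_sT$. The same argument applies to the dotted relation. Put
$$
\Theta=\varpi^{p-1}+B_i^{p-1}\ \text{ on }C_i,\qquad \Omega=\Big\{\sum B_j\le\sqrt T\,\varpi\Big\}.
$$
The complement of $\Omega$ contains the $D_i$, has bounded diameter, and has measure $O(\sqrt T)$.

For a positive function $\kappa$ let $\|\phi\|_\kappa=\sup|\phi|/\kappa$, and let $\kappa_*$ be the minimum of $\kappa$ on the support of $\varrho$. In (a) we put $\kappa_*=1$.

\begin{df}
A family of weights $\kappa$ is \textbf{admissible} if:
\begin{description}
\item[(A1)] $\kappa\asymp\kappa(\xi_i)$ on $D_i$, and $G(\Theta\kappa)\le C\kappa$;
\item[(A2)] $G(\Theta\kappa\one_{X\setminus\Omega})=o(\kappa)$ outside $\bigcup D_i$, and $G(\Theta\kappa\one_{X\setminus(\Omega\cup D_i)})=o(\kappa)$ on $D_i$;
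\item[(A3)] $\int_{\bigcup D_i}\kappa=o(\kappa_*)$, and for all $\phi$ and $e$,
$$
\|\phi\|_\kappa+\frac{|e|}{\kappa_*}\le C\big\|\phi-G(N'(w)\phi+e\cdot\varrho)\big\|_\kappa+\frac C{\kappa_*}\Big|\int\varrho\,\phi\Big| .
$$
\end{description}
\end{df}

\begin{lem}\label{l:adm}
The weight $\varpi$ is admissible.
\end{lem}

This is proved in the Appendix. We use (A1) and (A2) through the following immediate consequence. Suppose that $|h|\le C\Theta\kappa$, that $h=o(\Theta\kappa)$ on $\Omega$, and that $h=\e_i^{-\sigma}h_i(y_i)+o(\Theta\kappa)$ on $D_i$, where $|h_i|\le C\kappa(\xi_i)U^{p-1}$ on $\R^m$. Then
\begin{equation}\label{e:dec}
Gh=\sum_i\one_{D_i}\,(G_0h_i)(y_i)+o(\kappa).
\end{equation}

Let $\psi_i$ be $\psi(y_i)$, cut off smoothly at the scale $\e_i^{3/4}$ so as to be supported in $D_i$. Our approximate solution is
$$
\bar u=\sum_i(b_i+\omega_i\psi_i)-w,\qquad \bar c_i=\gamma_i+\omega_i\gamma_*,\qquad\text{where }\ \omega_i=\pi_i-v(\xi_i).
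$$
It is an approximate zero of the map
$$
\mathcal F(u,c,e)=\Big(u-G\big(N(u)+\textstyle\sum c_i\cdot\rho_i+e\cdot\varrho\big),\ \big(\ang{\rho_i,u}\big)_i,\ \displaystyle\int\varrho\,(u+v)\Big).
$$
We measure functions by $\|\cdot\|_\varpi$ and vectors by the maximum norm.

\begin{lem}\label{l:res}
$\mathcal F(\bar u,\bar c,0)=o(1)$. If $(\phi,\hat c,e)=o(1)$ is held fixed, the dotted derivative of $\mathcal F(\bar u+\phi,\bar c+\hat c,e)$ is also $o(1)$.
\end{lem}

\begin{pf}
The errors in Lemma \ref{l:one}(ii) add up to $o(\varpi)$. Indeed, on $C_i$ the centres within distance $s$ contribute at most $C\e_i^{r-a}+Cs^r+o(1)$ by \eqref{e:others}, and the others at most $C_sT\varpi$. So, up to $o(\varpi)$, the first component of $\mathcal F(\bar u,\bar c,0)$ is
$$
\sum\omega_i\psi_i-G\Big(h+\sum\omega_i\gamma_*\cdot\rho_i\Big),\qquad h=N(\bar u)+N(w)-\sum b_i^p .
$$
On $C_i$ we have $\bar u=b_i+O(\varpi)$, so $|h|\le C\Theta\varpi$. On $\Omega$ we have $h=o(\Theta\varpi)$. On $D_i$ the function $b_i$ is large and $\bar u-b_i=\omega_i(1+\psi)+o(1)$, so
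$$
h=\e_i^{-\sigma}pU^{p-1}\omega_i(1+\psi)+o(\Theta).
$$
By \eqref{e:dec} and \eqref{e:psi} the first component is $o(\varpi)$. The second is $o(1)$ because $b_i$ and $1+\psi$ satisfy the constraint exactly. The third is $o(1)$ because $\bar u+v\to0$ in $L^1_{\rm loc}$.

For the derivative put $u=\bar u+\phi$. The role of $h$ is now played by $h'=N'(u)\dot{\bar u}-\sum N'(b_i)\dot b_i$. Since $|\dot b_i|\le CB_i$, we again have $|h'|\le C\Theta\varpi$, and $h'=o(\Theta\varpi)$ on $\Omega$. On $D_i$, since $\dot\omega_i=\dot\pi_i$,
\begin{align*}
h'&=N''(b_i)\,\dot b_i\,\omega_i(1+\psi)+N'(b_i)\big(\omega_i(1+\psi)\big)^{\textstyle\cdot}+o(\Theta)\\
&=\big(\e_i^{-\sigma}pU^{p-1}\omega_i(1+\psi)\big)^{\textstyle\cdot}+o(\Theta).
\end{align*}
Now use \eqref{e:dec} and the dotted derivative of the first identity in \eqref{e:psi}, evaluated at $y_i$ and multiplied by $\omega_i$. The extra term $G(\sum\hat c_i\cdot\dot\rho_i)$ is $o(\varpi)$ by (A1). In the second component only $u-b_i-\omega_i(1+\psi)$ contributes, and it is $o(1)$ on $D_i$ together with its dotted derivative. The third component has derivative $O(T)$.
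\end{pf}

\section{Reduction to finite dimensions}

\begin{lem}\label{l:lin}
Let $\kappa$ be admissible and $\|u-\bar u\|_\varpi=o(1)$. Measure functions by $\|\cdot\|_\kappa$, the $i$-th multiplier and constraint in units of $\kappa(\xi_i)$, and $e$ and the last constraint in units of $\kappa_*$. Then the differential of $\mathcal F$ at $u$ has a uniformly bounded inverse.
\end{lem}

\begin{pf}
The differential is a compact perturbation of the identity, so an a priori bound suffices. Let $(\phi,c,e)$ have norm $1$ and image of norm $\eta$. Put
$$
\phi_1=\sum\one_{D_i}G_0\big(pU^{p-1}\one_{D_i}\phi+c_i\cdot\rho\big),\qquad\phi_2=\phi-\phi_1 .
$$
Apply \eqref{e:dec} to $(N'(u)-N'(w))\phi+\sum c_i\cdot\rho_i$, and note that $N'(w)\phi_1=o(\Theta\kappa)$. This gives
$$
\|\phi_2-G(N'(w)\phi_2+e\cdot\varrho)\|_\kappa\le\eta+o(1).
$$
By (A3), $\|\phi_2\|_\kappa+|e|/\kappa_*\le C\eta+o(1)$. The image of $(\one_{D_i}\phi,c_i)$ under \eqref{e:iso} is therefore bounded on $\R^m$ by $(C\eta+o(1))\kappa(\xi_i)$, and so is $(\one_{D_i}\phi,c_i)$ itself. Outside the $D_i$ we have $\phi=\phi_2$. Hence $1\le C\eta+o(1)$.
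\end{pf}

Since $|N'(s)-N'(s')|\le C|s-s'|^{p-1}$, the differential of $\mathcal F$ is H\"older continuous, uniformly in $k$. The two preceding lemmas and the contraction principle give a zero $(u,c,e)$ of $\mathcal F$, unique in a ball of fixed radius about $(\bar u,\bar c,0)$. By the implicit function theorem it is a $C^1$ function of all the parameters, and
\begin{equation}\label{e:sol}
(u-\bar u,\ c-\bar c,\ e)=o(1),\quad\text{together with its dotted derivatives.}
\end{equation}
We define the reduced energy by $F=J(u)$. We need it only in situations (a) and (c).

\begin{pro}\label{p:red}
The reduced energy has the following properties.
\begin{description}
\item[(i)] $\partial F/\partial t_i=\partial f_i/\partial t_i+v(\xi_i)-\pi_i+o(1)$, and the dotted derivatives of the error are $o(1)$.
\item[(ii)] If $F^{(i)}$ is the reduced energy of the configuration without its $i$-th bubble, then
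$$
F=F^{(i)}+E+f_i+t_i\big(v(\xi_i)-\pi_i+o(1)\big).
$$
\item[(iii)] In situation (c), if $F$ is critical with respect to all the parameters, including $\zeta,\la,R$, then $J'(u)=0$.
\end{description}
\end{pro}

\begin{pf}
We have $J'(u)=\sum c_i\cdot\rho_i+e\cdot\varrho$. Only the $i$-th constraint depends on $(\xi_i,\e_i)$. Differentiating the constraints, we find
$$
\e_i\partial_{\e_i}F=-\e_i^\beta\,c_i\cdot\ang{\rho_i',u}.
$$
By \eqref{e:sol}, $c_i=\gamma_i+\omega_i\gamma_*+o(1)$ and $\ang{\rho'_i,u}=\ang{\rho'_i,b_i}+O(1)$. Also $\e_i^a\gamma_i=o(1)$ and $\e_i^a\ang{\rho_i',b_i}=(1,0,\dots,0)+o(1)$. All four relations may be dotted. Since $\e_i\partial_{\e_i}=ac_0\e_i^a\partial_{t_i}$, assertion (i) follows from \eqref{e:psi} and \eqref{e:f}.

Let $t_i\to0$ with the other parameters fixed. Then $u-b_i$ stays bounded, $c_i\cdot\rho_i\to0$ in $L^1$, and by the equation a subsequence of $u$ converges in $L^p$. By uniqueness the limit is the zero of $\mathcal F$ for the smaller configuration. From
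$$
J(u)=\Big(\frac12-\frac1q\Big)\int|u|^q-\frac12\,e\cdot\int\varrho\,v
$$
we get $F\to F^{(i)}+E$. As $\pi_i$ does not depend on $t_i$, integrating (i) gives (ii).

For (iii), use as independent variables the parameters of the background and the centres and scales of the bubbles in the original metric. The computation above gives $\e_i\nabla_{(\e_i,\xi_i)}F=-\e_i^a(\mathrm{Id}+o(1))c_i$, so $c_i=0$. If $\partial$ is one of $\la\partial_\la$, $\la\partial_\zeta$, $\partial_R$, then
$$
0=\partial F=-e\cdot\int\big(\varrho\,\partial v+(u+v)\,\partial\varrho\big).
$$
In the rescaled variables the second term of the integral is $o(1)$. The functions $\partial v$ converge to a spanning set of the kernel at $V_R$, because $V$ is nondegenerate. Hence $e=0$.
\end{pf}

\section{A nondegenerate solution of the problem at infinity}

\begin{pro}\label{p:V}
There is a nondegenerate sign-changing solution $V$ on $S^m$ which has a zero where $\nabla V\neq0$.
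\end{pro}

Write $S^m\subset\mathbb C\times\R^{m-1}$. For a large integer $k$, unrelated to that of Theorem \ref{t:precise}, put
$$
\delta=2\pi/k,\qquad \xi_l=(e^{il\delta},0),\qquad \kappa_l=(1+|x-\xi_l|/\delta)^{-\beta},\qquad -k/2<l\le k/2 .
$$
We work in situation (b), with all $t_l$ equal to $t\asymp\delta^\beta$. Thus $\e\asymp\delta^2$, and $T\to0$ as $k\to\infty$. Moreover $\Theta$ is bounded outside the balls $\{|x-\xi_l|<\delta\}$, and its integral over each of them is $O(\delta^m)$. The next lemma is proved in the Appendix.

\begin{lem}\label{l:ring}
The nonzero combinations of the $\kappa_l$ with nonnegative coefficients are admissible, uniformly in the coefficients.
\end{lem}

\noindent{\sc Proof of Proposition \ref{p:V}}.

\emph{Step 1: existence.} By uniqueness, the zero of $\mathcal F$ is invariant under $O(m-1)$ and under the symmetries of the polygon. So $e=0$, and only the common radial component $c^0$ of the $c_l$ can be nonzero. By \eqref{e:sol},
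$$
c^0=ac_0\Big(t\delta^{-\beta}\sum_{l\in\mathbb Z\setminus0}|l|^{-\beta}-w\Big)+o(1).
$$
It therefore vanishes for some $t=(\tau_0+o(1))\delta^\beta$, where $\tau_0\sum_{l\ne0}|l|^{-\beta}=w$. We obtain a solution $V=\sum b_l-w+o(1)$.

Let $\chi_l$ be a radial cutoff which equals $1$ for $|x-\xi_l|\le\delta/8$ and $0$ for $|x-\xi_l|\ge\delta/4$. Put $\Gamma_l=G(\chi_lN(V))$ and $Y_l=V-\Gamma_l$. We have $N(V)=\sum b_l^p+O(\Theta)$ and $\delta^m=o(t)$. Hence, at the scale $\delta$, the measure $\chi_lN(V)/t$ concentrates to a unit mass at $\xi_l$. In normal coordinates at $\xi_0$ dilated by $1/\delta$,
\begin{equation}\label{e:lim}
\Gamma_l\to\tau_0|x-le_1|^{-\beta},\qquad Y_0\to Y:=\tau_0\sum_{l\neq0}|x-le_1|^{-\beta}-w .
\end{equation}
Away from the poles $V$ is bounded, so potential estimates give first H\"older and then $C^{1,\alpha}$ bounds at this scale. Thus the convergence is $C^1$ away from the poles of the limits. It is smooth away from the supports of the sources. Note that $Y(0)=0$ and $\nabla Y(0)=0$. The limit of $V$ changes sign and has a negative derivative in the distance to the $x_1$-axis. So $V$ has a regular zero.

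\emph{Step 2: coefficients of a kernel element.} Let $\phi=G(N'(V)\phi)$. Since $V\to-w$ in $L^1$, we can subtract some $\cK V$ and assume $\int\varrho\,\phi=0$. We must show that $\phi$ is then generated by a rotation. By symmetry, the elements generated by rotations do satisfy $\int\varrho\,\phi=0$.

Let $K_l^0$ be the gradient conformal field which vanishes at $\xi_l$ with derivative the identity. Let $K_l^1$ be $\delta$ times the rotation of $\mathbb C$. For $2\le j\le m$, let $K_l^j$ be $\delta$ times the rotation which turns $\xi_l$ towards the $(j-1)$-th axis of $\R^{m-1}$. The corresponding operators $\cK_l^j$ converge to $a+(x-le_1)\cdot\nabla$ for $j=0$ and to $\partial_j$ for $j\ge1$. Put $\Psi_l^j=\chi_l\cK_l^jV$. The matrix $\ang{\rho_l^i,\Psi_l^j}$ is diagonal by symmetry, and its diagonal entries are nonzero because $V=b_l+O(1)$ near $\xi_l$. So there are unique vectors $z_l=(z_l^0,\dots,z_l^m)$ with
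$$
\phi=\phi'+\sum z_l\cdot\Psi_l,\qquad\ang{\rho_l,\phi'}=0\ \text{ for all }l .
$$
If $\cK^*$ is the adjoint of $\cK$, conformal covariance gives $N'(V)\cK V=-\cK^*N(V)$ and $\cK G=-G\cK^*$. Therefore
\begin{align*}
R_l^j&:=G(N'(V)\Psi_l^j)-\Psi_l^j\\
&\phantom{:}=(1-\chi_l)\cK_l^j\Gamma_l-\chi_l\cK_l^jY_l-G\big((K_l^j\chi_l)N(V)\big).
\end{align*}
By Step 1, $|R_l^j|\le C\kappa_l$, and the last term is $O(\delta^\sigma\kappa_l)$. On $\{|x-\xi_0|<\delta/10\}$ these bounds also hold for derivatives at the scale $\delta$, since the sources lie outside a larger ball. Now
\begin{equation}\label{e:H}
\phi'-G(N'(V)\phi')=H:=\sum z_l\cdot R_l,\qquad \Big|\int\varrho\,\phi'\Big|\le C\delta^m\sum|z_l| .
\end{equation}
Lemmas \ref{l:lin} and \ref{l:ring} yield $|\phi'|\le C\sum|z_l|\kappa_l$. In particular the sequence $(z_l)$ determines $\phi$.

\emph{Step 3: equations for the coefficients.} Put $|z|_*=\max_l|z_l|\ang l^{-2}$. Multiply the equation in \eqref{e:H} by $N'(V)\Psi_0^j$ and integrate. By the symmetry of $G$,
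$$
\int N'(V)\Psi_0^j\,H=-\int N'(V)\,\phi'R_0^j .
$$
Since $\int\Theta\kappa_l\kappa_0\le C\delta^m\ang l^{\sigma-\beta}$ and $\beta>\sigma+3$, the right side is $O(\delta^m|z|_*)=o(t|z|_*)$. On the left, the region $|x-\xi_0|\ge\delta/20$ contributes $O(\delta^m|z|_*)$. Near $\xi_0$ we integrate by parts and get $-t\big((\cK_0^jH)(\xi_0)+o(|z|_*)\big)$. So the value of $H$ at $\xi_0$, and its gradient at the scale $\delta$, are $o(|z|_*)$.

Suppose that $z_0^j=0$ for $j\ge1$. The term $l=0$ of $H$ then contributes only $o(|z|_*)$, because $Y$ vanishes to second order at $0$. By \eqref{e:lim}, the function $\sum_{l\ne0}(-az_l^0+\sum_{j\ge1}z_l^j\partial_j)|x-le_1|^{-\beta}$ has value and gradient $o(|z|_*)$ at $0$. That is,
\begin{align}
\sum_{l\ne0}\big(-az_l^0\,|l|^{-\beta}+\beta z_l^1\,l|l|^{-\beta-2}\big)&=o(|z|_*),\label{e:k0}\\
\sum_{l\ne0}\big(-az_l^0\,l|l|^{-\beta-2}+(\beta+1)z_l^1\,|l|^{-\beta-2}\big)&=o(|z|_*),\label{e:k1}\\
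\sum_{l\ne0}z_l^j\,|l|^{-\beta-2}&=o(|z|_*),\qquad j\ge2.\label{e:k2}
\end{align}

\emph{Step 4: Fourier modes.} The complexified space of coefficient sequences is invariant under the symmetries of $V$. It is therefore spanned by sequences $e^{il\vartheta}z$, with $\vartheta\in\delta\mathbb Z\cap(-\pi,\pi]$ and with $z$ of the form $(0,0,z')$ or $(z^0,z^1,0)$. Put
$$
\mathsf A=\sum_{l\ge1}\frac{\cos l\vartheta}{l^{\beta}},\qquad \mathsf B=\sum_{l\ge1}\frac{\sin l\vartheta}{l^{\beta+1}},\qquad \mathsf C=\sum_{l\ge1}\frac{1-\cos l\vartheta}{l^{\beta+2}} .
$$
In what follows the tails $l>k/2$ are absorbed in the errors. As $\beta\ge5$, we have $\sum_{l\ge2}l^{-\beta}<0.04$. Using $|\sin l\vartheta|\le l|\sin\vartheta|$ and $1-\cos l\vartheta\le l^2(1-\cos\vartheta)$, we get
\begin{equation}\label{e:ABC}
\mathsf A\le\cos\vartheta+0.04,\qquad|\mathsf B|\ge0.96\,|\sin\vartheta|,\qquad1\le\frac{\mathsf C}{1-\cos\vartheta}\le1.04 .
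\end{equation}

Let $z=(0,0,z')$. The modes $\vartheta=\pm\delta$ are those of the rotations which tilt the circle; here we use that, by parity, a rotation fixing $\xi_l$ has $z_l=0$. For any other $\vartheta$, take the even part in $l$ and subtract a tilt. This produces the sequence $(\cos l\vartheta-\cos l\delta)z'$, and \eqref{e:k2} gives
$$
(\mathsf C(\vartheta)-\mathsf C(\delta))\,z'=o(\vartheta^2+\delta^2)|z'|.
$$
Since $\vartheta=0$ or $|\vartheta|\ge2\delta$, \eqref{e:ABC} forces $z'=0$.

Let $z=(z^0,z^1,0)$. The constant sequence $(0,1,0)$ is that of the rotation of $\mathbb C$. Using this and the reflection $(z_l^0,z_l^1)\mapsto(z^0_{-l},-z^1_{-l})$, we obtain the sequences
$$
(z^0\cos l\vartheta,\ iz^1\sin l\vartheta,\ 0)\quad\text{and}\quad(iz^0\sin l\vartheta,\ z^1(\cos l\vartheta-1),\ 0).
$$
Apply \eqref{e:k0} to the first and \eqref{e:k1} to the second. With $\mu=|z^0|+|\vartheta z^1|$,
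$$
a\mathsf Az^0-i\beta\mathsf Bz^1=o(\mu),\qquad ia\mathsf Bz^0+(\beta+1)\mathsf Cz^1=o(|\vartheta|\mu).
$$
If $\vartheta=0$ the first equation gives $z^0=0$. Otherwise $z=0$, provided that
\begin{equation}\label{e:det}
\beta\mathsf B^2-(\beta+1)\mathsf A\mathsf C\ge c\,\vartheta^2 .
\end{equation}
For $\sigma=2$, the positivity of the left side is the condition found in \cite{MW}. If $\cos\vartheta\le-\frac12$, \eqref{e:det} is clear from \eqref{e:ABC}. If $\cos\vartheta\ge-\frac12$, the left side divided by $\beta(1-\cos\vartheta)$ is at least
$$
0.92\,(1+\cos\vartheta)-1.25\,(\cos\vartheta+0.04)_+\ge0.4 .
$$
So for large $k$ only rotations remain.\hfill\rule{2mm}{2mm}

\medskip
We fix one such $V$ for the rest of the paper.

\section{Expansion of the functional near infinity}

We consider first one standard bubble, that is, situation (a) with $k=1$. We then consider the background alone, that is, situation (c) with $k=0$. In both cases the equation shows that $u$ is $H^1$-close to a concentrated Euclidean solution, $U$ or $-V_R$. By nondegeneracy, the Hessian of $J$ is uniformly invertible on the space of variations which preserve the constraints. Hence, if $\tilde u\in H^1(M)$ satisfies the same constraints as $u$ and is $H^1$-close to it, then
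\begin{equation}\label{e:LS}
J(u)=J(\tilde u)+O(\|J'(\tilde u)\|^2).
\end{equation}
In (a) the constraints are homogeneous, and the only negative direction of the limiting Hessian is $U$. So in (a) we also have
\begin{equation}\label{e:min}
J(u)\le J(\tilde u)\quad\text{if in addition }J'(\tilde u)\tilde u=0 .
\end{equation}

We use Fermi coordinates in case (i) and normal coordinates in case (ii). In them $g_{ij}=\delta_{ij}+O(|x|^\sigma)$. Since $\sigma<a$, a Euclidean solution which is concentrated at the scale $\e$ and cut off at a fixed distance satisfies $\|J'\|=O(\e^\sigma)$.

\begin{lem}\label{l:f}
$f(\xi,\e)=f_{2\sigma}(\xi)\e^{2\sigma}+O(\e^{2\sigma+1})$, and $f_{2\sigma}(\xi)<0$ wherever $\cT(\xi)\neq0$.
\end{lem}

\begin{pf}
By Proposition \ref{p:red}(ii), $F=E+f+o(\e^a)$, and $a>2\sigma$. Let $\tilde u_\e$ differ from the standard bubble with parameters $(\xi,\e)$ by $o(1)$ in $H^1$. Since $\int\rho^jZ_l=\delta_{jl}$, it satisfies the constraints of some $(\xi',\e')$ with $\e'/\e\to1$ and $d(\xi,\xi')=o(\e)$.

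First let $\tilde u_\e$ be the cut-off bubble. The standard bubble defines a round ball in case (i) and a round sphere in case (ii). These metrics are critical for the Einstein--Hilbert action, with its boundary term, at fixed boundary area and at fixed volume respectively. Hence the term of $J(\tilde u_\e)$ which is linear in $g_{ij}-\delta_{ij}$ vanishes up to cutoff errors $O(\e^\beta)$, and $J(\tilde u_\e)=E+O(\e^{2\sigma})$. By \eqref{e:LS}, $f(\xi',\e')=O(\e^{2\sigma})$. Since $\xi$ is arbitrary, induction on the degree shows that the coefficients of $f$ of degree less than $2\sigma$ vanish.

If $\cT(\xi)\ne0$, there are test functions $\tilde u_\e$ of the above kind whose Sobolev quotient is less than the Euclidean constant by at least $c\,\e^{2\sigma}$. For $n\ge7$ this is due to Aubin \cite{Au} in case (ii) and to Escobar \cite{E} in case (i); see also \cite{Ma} and \cite[Section 3]{Al2}. Normalize them so that $J'(\tilde u_\e)\tilde u_\e=0$ and apply \eqref{e:min}.
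\end{pf}

Let $\mathcal Y$ be the compact manifold of triples $\mathsf y$ formed by a point $\zeta\in X$, a frame at $\zeta$, and $R\in O(m+1)$. Let $F_0(\mathsf y,\la)$ be the reduced energy in situation (c) with $k=0$.

\begin{lem}\label{l:A}
$F_0=J(V)+\la^\sigma A(\mathsf y)+O(\la^{\sigma+1})$, where $A$ is continuous. If $\cT\not\equiv0$, then $\max A>0$.
\end{lem}

\begin{pf}
Apply \eqref{e:LS} to $-v$, extended in case (i) by cutting off the Euclidean harmonic extension of $-V_R$. This gives the expansion, where $A$ is the first variation of the energy of $V_R$ in the direction of the term of degree $\sigma$ in $g_{ij}-\delta_{ij}$.

In case (ii), the first variation of the energy of a Euclidean solution $W$ under a change $h$ of the metric is a nonzero constant times $\int\ang{S_W,h}$, where
$$
S_W=\text{trace-free part of }\ dW\otimes dW-\tfrac{n-2}{4(n-1)}\nabla^2(W^2).
$$
It vanishes on conformal changes and on Lie derivatives, so $\operatorname{div}S_W=0$. The relevant direction is $h_{ij}=-\frac13R_{ikjl}x^kx^l$, whose Ricci part is a sum of such trivial variations. We put $\cT[x]=\cT(\cdot,x,\cdot,x)$.

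In case (i), let $I\!I$ be the second fundamental form. The relevant direction is $-2x_nI\!I$. It is the Lie derivative of the Euclidean metric along $(-x_nI\!I\,x,\frac12I\!I(x,x))$, where $x\in\R^m$, so it amounts to a normal displacement $\frac12I\!I(x,x)$ of the boundary. A displacement $h$ changes the energy by a nonzero constant times $\int_{\R^m}S_Wh$, where
$$
S_W=|\nabla_xW|^2-(\partial_nW)^2-\tfrac{n-2}{2(n-1)}\Delta_x(W^2).
$$
By conformal invariance $S_W$ annihilates $1$, $x_j$ and $|x|^2$. We put $\cT[x]=\cT(x,x)$.

In both cases $S_W=O(\ang x^{-2\beta-2})$, which justifies the integrations by parts. Thus $A$ is a nonzero constant times $\ell_{V_R}(\cT(\zeta))$, where
$$
\ell_W(\cT)=\int_{\R^m}\ang{S_W,\cT[x]} .
$$
The algebraic tensors $\cT$ form a nontrivial irreducible $O(m)$-module. So if $\ell_{V_R}\ne0$ and $\cT(\zeta)\neq0$, then $A$, as a function of the frame, has mean zero and is not identically zero. It remains to find $R$ with $\ell_{V_R}\neq0$.

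Suppose there is none, and let $W=V_{\rm Id}$. The condition $\ell=0$ is preserved by translations and dilations. Up to these, the Kelvin transform of $W$ about any point is some $V_R$. Under inversion the variation $\cT[x]$ becomes $\cT[x]\,|x|^{-2\sigma}$. By conformal invariance of the energy, the convolution of $S_W$ with $\cT[x]\,|x|^{-2\sigma}$ therefore vanishes identically, for every $\cT$.

The entries of $\cT[x]$ are harmonic quadratic polynomials. Away from the origin, the Fourier transform of $\cT[x]\,|x|^{-2\sigma}$ is thus a nonzero multiple of $\cT[\eta]\,|\eta|^{2\sigma-m-4}$. So $\ang{\widehat S_W(\eta),\cT[\eta]}=0$ for all $\cT$ and $\eta\neq0$. In case (i) this gives $S_W=0$ at once. In case (ii), $\widehat S_W(\eta)$ is a trace-free symmetric form on $\eta^\perp$ and $\cT[\eta]$ runs through all real forms of this kind, so again $S_W=0$. But the formulas show that $S_W\neq0$ at a regular zero of $W$. This contradicts Proposition \ref{p:V}.
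\end{pf}

\section{Proof of Theorem \ref{t:precise}}

We work in situation (c). Put
$$
\theta=\frac{2\sigma}a<1,\qquad\tau=\la^{\frac{2\sigma}{1-\theta}},\qquad t_i=\tau s_i,\qquad h_R=\max_{\R^m}V_R .
$$
As $V$ changes sign, $h_R$ lies between two positive constants, and the sets $\{V_R\ge h_R/2\}$ lie in a fixed ball. Since $\cT$ has no zero, Lemma \ref{l:f} gives a continuous function $\mu>0$ on $X$ such that
\begin{equation}\label{e:fi}
f_i=-\tau\,\mu(\zeta)\,s_i^\theta\,(1+o(1)).
\end{equation}
This relation can be differentiated in $s_i$. Let $s_*=s_*(\mathsf y)$ be the minimum point of $h_Rs-\mu(\zeta)s^\theta$ on $(0,\infty)$, and let $-D(\mathsf y)$ be the minimum value. The function $D$ is continuous and positive.

Let $\la_k$ be the value of $\la$ for which $k\tau=\la^\sigma$. We use constants $\Lambda,L>1$ and $\eta>0$, independent of $k$, which are chosen below. Let $\mathcal D_k$ be the compact set of all $(\mathsf y,\la,\xi_1,\dots,\xi_k)$ such that
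$$
\Lambda^{-1}\le\frac\la{\la_k}\le\Lambda,\qquad v(\xi_i)\ge\frac{h_R}2,\qquad\bar\pi_i:=\tau\sum_{j\ne i}d(\xi_i,\xi_j)^{-\beta}\le\eta .
$$
Distances refer to $\la^{-2}g$. For $s\in[L^{-1},L]^k$ we have $T\le C\la_k^\sigma$ and $\bar\pi_i/L\le\pi_i\le L\eta$. So Section 3 applies, and its errors tend to zero as $k\to\infty$.

\begin{lem}
If $L$ is large and then $\eta$ is small, the function $s\mapsto F$ has a unique minimum point in $[L^{-1},L]^k$, and this point is interior.
\end{lem}

\begin{pf}
By Proposition \ref{p:red}(i),
$$
\partial F/\partial t_i=v(\xi_i)-\theta\mu(\zeta)s_i^{\theta-1}-\pi_i+o(1).
$$
For large $L$ and small $L\eta$ this is negative at $s_i=L^{-1}$ and positive at $s_i=L$. We may also assume $L^{-1}<s_*<L$. By the dotted form of the same estimate, the matrix $(t_j\,\partial^2F/\partial t_i\partial t_j)$ differs from the diagonal matrix with entries $\theta(1-\theta)\mu(\zeta)s_i^{\theta-1}$ by at most $L\eta+o(1)$, as an operator on $\ell^\infty$. For small $\eta$ its eigenvalues have positive real parts. It is similar to the symmetric matrix $(\sqrt{t_it_j}\,\partial^2F/\partial t_i\partial t_j)$. Hence $F$ is strictly convex in $s$.
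\end{pf}

It follows that $\widehat F=\min_sF$ is a $C^1$ function on $\mathcal D_k$. By Proposition \ref{p:red}(iii), its interior critical points give solutions. We shall show that its maximum is interior. The next lemma provides room for the bubbles near a maximum point of $V_R$.

\begin{lem}\label{l:room}
Fix $(\mathsf y,\la)$ and at most $k$ ``old'' points. There are $k$ ``new'' points at which $v=h_R+o(1)$, such that the sum $\tau\sum d(x,\xi)^{-\beta}$ over the new points $\xi\neq x$ is $o(1)$ at every old or new point $x$, and the sum over the old points is $o(1)$ at every new point.
\end{lem}

\begin{pf}
Let $r_1=(k\tau)^{1/(2\beta)}=o(1)$. In the ball of radius $r_1$ about a maximum point of $V_R$, take a cubic lattice with between $3k$ and $Ck$ points. Discard the lattice points closer to an old point than half the mesh. At least $2k$ points remain. Since $\beta<m$, their sum at any old or remaining point is at most $Ck\tau r_1^{-\beta}=C(k\tau)^{1/2}$. Add these bounds over the old points. It follows that at $k$ or more of the remaining points, the sum over the old points is also at most $C(k\tau)^{1/2}$.
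\end{pf}

\begin{pro}
For a suitable $\Lambda$ and all large $k$, every maximum point of $\widehat F$ lies in the interior of $\mathcal D_k$.
\end{pro}

\begin{pf}
At a maximum point, let $I$ be the set of indices for which $\bar\pi_i\ge\eta/2$ or $v(\xi_i)=h_R/2$. Suppose that $I\ne\emptyset$. Keep the other points, and replace those indexed by $I$ with new points from Lemma \ref{l:room}. The new configuration lies in $\mathcal D_k$. Let $s'$ be its minimizing vector, and let $F'$ be the reduced energy of the kept bubbles with the sizes $s'_j$, $j\notin I$. Inserting the new bubbles one at a time, we get from Proposition \ref{p:red}(ii) and \eqref{e:fi}
$$
\widehat F(\text{new})\ge F'+|I|\big(E-\tau D-o(\tau)\big).
$$
In the old configuration use the sizes $s_j'$ for $j\notin I$ and $s_*$ for $i\in I$. When the bubbles indexed by $I$ are inserted one at a time, each interaction involving one of them is counted once. Hence
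\begin{align*}
\widehat F(\text{old})&\le F'+\sum_{i\in I}\Big(E-\tau D-\tau s_*\big(h_R-v(\xi_i)+\tfrac12\pi_i\big)+o(\tau)\Big)\\
&\le F'+|I|\big(E-\tau D-c\tau\big),
\end{align*}
with $c>0$ independent of $k$. This contradicts maximality, so $I=\emptyset$.

It remains to consider $\la$. Insert all the bubbles one at a time with $s_i=s_*$. This gives $\widehat F\le F_0+k(E-\tau D+o(\tau))$ on $\mathcal D_k$. For the points given by Lemma \ref{l:room} with no old points, the reverse inequality holds as well. Write $\la=\nu\la_k$. By Lemma \ref{l:A},
\begin{equation}\label{e:final}
\max_{\xi_1,\dots,\xi_k}\widehat F=J(V)+kE+\la_k^\sigma\Big(\nu^\sigma A(\mathsf y)-\nu^{\frac{2\sigma}{1-\theta}}D(\mathsf y)+o(1)\Big).
\end{equation}
Since $\max A>0$, the function $\nu^\sigma A-\nu^{2\sigma/(1-\theta)}D$ has a positive supremum. Uniformly on $\mathcal Y$, it tends to $0$ as $\nu\to0$ and to $-\infty$ as $\nu\to\infty$. If $\Lambda$ is large, the maximum of \eqref{e:final} is therefore not attained at $\nu=\Lambda^{\pm1}$.
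\end{pf}

\noindent{\sc Proof of Theorem \ref{t:precise} completed}.\enspace
A maximum point of $\widehat F$ gives a critical point $u_k$ of $J$. It is bounded, hence a classical solution. Its energy is given by \eqref{e:final}. It changes sign, because in the rescaled metric it equals $-V_R+o(1)$ on bounded sets, outside a set of measure $o(1)$. The scales are $\la\asymp\la_k$ and $\la\e_i\asymp\la\tau^{1/a}$, as stated. This proves Theorem \ref{t:precise}, and with it Theorem \ref{t:main}.\hfill\rule{2mm}{2mm}

\section{Appendix}

\noindent{\sc Proof of Lemma \ref{l:one}}.\enspace
Since $G$ is a classical pseudodifferential operator of order $-\sigma$, in our coordinates at $\xi$ we have
$$
G(y,z)=\sum_{l=0}^{\beta-1}G_l(y,z)+O\big((|y|+|z|)^r|y-z|^{-\beta}\big).
$$
Here $G_l$ is homogeneous of degree $l-\beta$, continuous in $\xi$, and bounded by $C(|y|+|z|)^l|y-z|^{-\beta}$. Logarithmic terms belong to the remainder. Splitting the integral at $|z|=2\ang y$ gives
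\begin{equation}\label{e:conv}
\int_{\R^m}\frac{(|y|+|z|)^i}{|y-z|^{\beta}}\,\ang z^{j-p\beta}\,dz\le C\ang y^{i+j-\beta}\qquad(i,j\ge0,\ i+j<\beta).
\end{equation}

We look for $\widetilde U=U+\sum_{0<l<\beta}\e^lU_l$ and $\tilde\gamma=\sum_{0<l<\beta}\e^l\gamma^{(l)}$ which solve
$$
\widetilde U=\Big(\sum\e^lG_l\Big)\big(\widetilde U^p+\tilde\gamma\cdot\rho\big),\qquad\int\rho\,\widetilde U=0,
$$
as formal series in $\e$ modulo $\e^\beta$. At order $l$ we must invert \eqref{e:iso}. By induction and \eqref{e:conv}, the right side is $O(\ang y^{l-\beta})$. So there is a unique solution with $U_l=O(\ang y^{l-\beta})$. The function $y\cdot\nabla U_l$ satisfies the same bound. Indeed, by homogeneity a dilation of $U_l$ solves the problem with dilated $U$ and $\rho$, and that problem depends smoothly on the dilation in the weighted norm.

If $r_0$ is small, then $\widetilde U\asymp U$ for $\e|y|\le2r_0$. Let $b$ be $\e^{-a}\widetilde U$, cut off between the radii $r_0$ and $2r_0$, and let $\gamma=\e^{-a}\tilde\gamma$. Then (i) and (iii) hold. In (ii) the terms of order less than $\beta$ cancel. What remains are Taylor remainders, where $\e\ang z\le C$, and cutoff errors, where $\e\ang z\ge c$. In either region we may adjust the power of $\e\ang z$, and that of $\e(|y|+|z|)$ inside the chart, so that the total order is $r$. By \eqref{e:conv} these terms are $O(\e^{r-a}\ang y^{r-\beta})$. Outside the ball of radius $r_0$, both terms in (ii) are $O(\e^a)$. The bounds on $y\cdot\nabla U_l$ allow the same computation after applying $\e\partial_\e$.\hfill\rule{2mm}{2mm}

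\medskip
\noindent{\sc Proof of Lemma \ref{l:adm}}.\enspace
We have $G\varpi^p\le C\varpi$ and $GB_j^p\le CB_j$. Since $2\sigma<m$, we also have
\begin{equation}\label{e:own}
G(B_i^{p-1})\le C\ang{d(\cdot,\xi_i)/\e_i}^{-\sigma},\qquad G(B_i^{p-1}\one_{X\setminus D_i})\le C\e_i^{\sigma/4}.
\end{equation}
Fix $L>1$ and evaluate at a point of $C_i$. On $C_j\cap\{B_j\ge L\}$ we have $\Theta\le CB_j^p/L$. By \eqref{e:others}, these sets with $j\neq i$ contribute at most $C\varpi/L$ in total. The set with $j=i$ is controlled by \eqref{e:own}. On the rest of $X\setminus\Omega$ we have $\Theta\le CL^{p-1}$, and the measure is $O(\sqrt T)$, so the contribution is $o(1)$. As $L$ is arbitrary, (A1) and (A2) follow on bounded sets. They extend to all of $X$, because $X\setminus\Omega$ is bounded and $\int_{X\setminus\Omega}\Theta=o(1)$.

The first part of (A3) is clear. The second is trivial in (a). In (b), and for $V_R$ on $\R^m$, it follows from nondegeneracy exactly as for \eqref{e:iso}. In (c), the part of the source outside a large ball is negligible by \eqref{e:tail}. On that ball $G$ and $w$ converge to $G_0$ and $V_R$. The Euclidean estimate then bounds $e$ and the restriction of $\phi$ to the ball, and the equation bounds $\phi$ elsewhere.\hfill\rule{2mm}{2mm}

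\medskip
\noindent{\sc Proof of Lemma \ref{l:ring}}.\enspace
It suffices to check (A1) and (A2) for a single $\kappa_l$. Since $\sigma<\beta<m$,
$$
G\kappa_l\le C(\delta+|x-\xi_l|)^\sigma\kappa_l .
$$
This gives $G(\kappa_l\one_{X\setminus\Omega})\le Cs^\sigma\kappa_l$ where $|x-\xi_l|\le s$, for each fixed $s>0$ and large $k$. Where $|x-\xi_l|\ge s$ the same function is $o(\delta^\beta)=o(\kappa_l)$, because $\kappa_l\le\delta^\beta|\cdot-\xi_l|^{-\beta}$ and $X\setminus\Omega$ has measure $o(1)$. This takes care of the bounded part of $\Theta$.

The part of $\Theta$ in the ball $\{|x-\xi_j|<\delta\}$ contributes at most $C\delta^\sigma\kappa_l(\xi_j)\kappa_j$ at distance at least $\delta/4$ from $\xi_j$, and $\sum_j\kappa_l(\xi_j)\kappa_j\le C\kappa_l$. Closer to $\xi_j$ we use \eqref{e:own}. So (A1) and (A2) hold.

For a combination $\kappa$ we have $\int\kappa\le C\kappa_*$ and $\int_{\bigcup D_j}\kappa\le C\delta^\sigma\k_*$. The operator in (A3) is invertible on $L^1$, which bounds $(\|\phi\|_{L^1}+|e|)/\kappa_*$ by the right side of (A3). Some power of $G$ has a bounded kernel, and $G\kappa\le C\kappa$. Iterating the equation therefore bounds $\|\phi\|_\kappa$.\hfill\rule{2mm}{2mm}

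\end{document}
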